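\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vph}{\varphi}
\newcommand{\ti}{\tilde}
\newcommand{\downto}{\downarrow}

\title{\sc expanding k\"ahler-ricci solitons\\ in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\parskip 8pt
\parindent 0pt
\maketitle

\begin{abstract}
Peachey and Topping classified the expanding Ricci solitons on surfaces by matching them with measures that scale under a conformal vector field. We extend this correspondence to K\"ahler-Ricci solitons of every dimension, with no assumption on curvature or asymptotics. On an arbitrary complex manifold we prove that every complete K\"ahler-Ricci flow on $(0,T)$ converges as $t\downto0$ to a closed positive current with zero Lelong numbers, and that this current determines the flow. Expanding solitons are therefore classified by currents that scale under the soliton vector field. If the universal cover is a bounded pseudoconvex domain, then every such current occurs. On $\C^n$, $n\geq2$, this is false, and we find the exact obstruction for gradient solitons with a positive diagonal vector field: they correspond bijectively to quasi-balanced pseudoconvex domains of finite volume.
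\end{abstract}

\section{Introduction}

A Ricci flow that starts from singular data often begins by expanding self-similarly at small scales. The solutions that model this behaviour are the expanding Ricci solitons. On surfaces they were classified by Peachey and Topping \cite{PT}. This paper treats the same problem for K\"ahler metrics of any dimension.

Throughout, $M$ is a connected complex manifold of dimension $n$, and $dd^c=i\partial\bar\partial$. A \emph{complete flow} on $M$ is a smooth family of complete K\"ahler forms with $\partial_t\omega=-\Ric(\omega)$. No curvature bound is assumed. If $g(t)$ denotes the underlying Riemannian metric, then $2g(t)$ is a Ricci flow in the usual normalisation.

Let $\omega$ be a complete K\"ahler form, and let $X$ be a complete real holomorphic vector field, with flow $\psi_s$. The family
\begin{equation}\label{solflow}
\omega(t)=t\,\psi_{-\log t}^*\omega,\qquad t>0,
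\end{equation}
satisfies $\partial_t\omega(t)+\Ric(\omega(t))=\psi_{-\log t}^*[\Ric(\omega)-\mathcal L_X\omega+\omega]$. It is therefore a complete flow exactly in the following situation.

\begin{defn}
A triple $(M,\omega,X)$ as above is an \emph{expanding soliton} if
$$\Ric(\omega)-\mathcal L_X\omega+\omega=0.$$
It is \emph{trivial} if $X$ is a Killing field, and \emph{gradient} if $X$ is the gradient of a function.
\end{defn}

Rotationally symmetric examples were found by Cao \cite{Cao} and by Feldman, Ilmanen and Knopf \cite{FIK}. Conlon, Deruelle and Sun \cite{CD,CDS} classified the gradient solitons whose curvature decays quadratically, with all derivatives, in terms of K\"ahler cones. More recently, Ganguly \cite{G1,G2} constructed nontrivial solitons on bounded pseudoconvex domains, and on certain other relatively compact Stein domains, starting from homogeneous currents. To our knowledge, for $n\geq2$ it was not known whether every soliton comes from a current, or whether the current determines it.

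When $n=1$, the classification in \cite{PT} is in terms of nonatomic Radon measures. In general we call a closed positive $(1,1)$-current \emph{admissible} if all its Lelong numbers vanish.

\begin{defn}
A \emph{current expander} is a triple $(M,\Theta,X)$, where $\Theta$ is an admissible current and $X$ is a complete real holomorphic vector field, such that
$$\psi_s^*\Theta=e^s\Theta\qquad\text{for all }s\in\R.$$
It is \emph{smoothable} if some complete flow, on some interval $(0,T)$, converges weakly to $\Theta$ as $t\downto0$. An \emph{isomorphism} of current expanders, or of solitons, is a biholomorphism that matches the remaining two entries of the triples.
\end{defn}

\begin{thm}[Solitons correspond to current expanders]\label{corresp}
Let $M$ be any complex manifold. For every expanding soliton $(M,\omega,X)$, the flow \eqref{solflow} has a weak limit $\Theta$ as $t\downto0$. The assignment $(M,\omega,X)\mapsto(M,\Theta,X)$ is a bijection from the expanding solitons on $M$ to the smoothable current expanders on $M$. The soliton is trivial if and only if $\Theta=0$. Two solitons are isomorphic if and only if their current expanders are.
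\end{thm}

For $n=1$, every current expander with $\Theta\neq0$ is smoothable by the existence theory of Topping and Yin \cite{TY3}, and we recover the correspondence of \cite[Theorem 1.4]{PT}. In higher dimensions we can decide smoothability in two settings, which generalise the disc and the plane.

For the second setting, fix $a=(a_1,\dots,a_n)$ with all $a_k>0$. Let $\zeta\in\C$ act on $\C^n$ by
$$\zeta\cdot z=(e^{a_1\zeta}z_1,\dots,e^{a_n\zeta}z_n),$$
and let $X_a$ be the vector field with flow $\psi_s(z)=s\cdot z$. A domain $G$ containing the origin is \emph{$a$-balanced} if $\zeta\cdot G\subset G$ whenever $\re\zeta\leq0$. Its Minkowski function is
$$u_G(z)=\inf\{e^s: s\in\R,\ (-s)\cdot z\in G\}.$$

\begin{thm}[Classification]\label{class}\
\begin{enumerate}
\item[(A)] Suppose the universal cover of $M$ is a bounded pseudoconvex domain in $\C^n$. Then every current expander on $M$ is smoothable. Thus the expanding solitons on $M$ are in bijection with all the current expanders on $M$.
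\item[(B)] The gradient expanding solitons $(\C^n,\omega,X_a)$ are in bijection with the $a$-balanced pseudoconvex domains $G\subset\C^n$ of finite Lebesgue measure. The soliton corresponding to $G$ has current $dd^cu_G$. If $G$ is $a$-balanced and pseudoconvex but has infinite measure, then $(\C^n,dd^cu_G,X_a)$ is a current expander that is not smoothable.
\end{enumerate}
\end{thm}

For example, take $n\geq2$, $a=(\frac12,\dots,\frac12)$ and
$$u_G=|z_1|^{2\gamma}|z|^{2-2\gamma},\qquad 0\leq\gamma<1.$$
Then $dd^cu_G$ is a K\"ahler cone metric away from a hyperplane. The measure of $G$ is a multiple of $\int_{S^{2n-1}}|z_1|^{-2n\gamma}$, so a soliton exists precisely when $\gamma<\frac1n$. In particular, the one-dimensional statement that every nontrivial expander gives a soliton is false in all higher dimensions. For $0<\gamma<\frac1n$ we obtain solitons whose cone collapses the entire hyperplane to its vertex.

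Theorem \ref{corresp} follows from a result about arbitrary complete flows. In \cite{PT} it is asked what becomes, in higher dimensions, of the correspondence between flows and their initial data. The next two theorems address the K\"ahler case.

\begin{thm}[Time zero limits exist and determine the flow]\label{main}
Let $M$ be any complex manifold.
\begin{enumerate}
\item[(i)] Every complete flow on $M\times(0,T)$ converges weakly to an admissible current as $t\downto0$.
\item[(ii)] Two complete flows on $M$ with the same limit agree for as long as both are defined.
\end{enumerate}
\end{thm}

For $n=1$, part (i) is due to Peachey and Topping \cite{PT}, and part (ii) to Topping and Yin \cite{TY4}, following Topping \cite{To} for smooth data. For compact $M$, see Guedj and Zeriahi \cite{GZ} and Di Nezza and Lu \cite{DL}. For noncompact $M$ and $n\geq2$, the closest result we know is that of Huang and Peng \cite{HP}, which also covers the Chern-Ricci flow. They prove uniqueness for smooth initial metrics that are bounded above by a complete reference metric with Ricci curvature bounded below, and that satisfy a positivity condition relative to it. Part (ii) needs none of these hypotheses.

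\begin{cor}\label{cone}
Two complete flows on $M$ whose limits agree outside a proper analytic subset coincide for as long as both are defined.
\end{cor}

Thus, on a resolution of a K\"ahler cone, at most one complete flow converges to the cone metric away from the exceptional set. Whenever a soliton of \cite{CD,CDS} comes out of the cone, it is the only such flow. L.~Chen \cite{LC} proved this under additional hypotheses on the competing flow, in response to a question from \cite{FIK}.

\begin{thm}[Existence]\label{exist}
Let $\Theta$ be an admissible current on $M$. There is a complete flow on $M\times(0,T)$ with limit $\Theta$ in each of the following cases.
\begin{enumerate}
\item[(A)] The universal cover of $M$ is a bounded pseudoconvex domain. Here $T=\infty$.
\item[(B)] $M=\C^n$, and $\Theta=dd^cu$ for a plurisubharmonic function $u$ with
\begin{equation}\label{integ}
\int_{\C^n}(1+|z|^2)^{\ep}e^{-u/\tau}\,dV<\infty
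\end{equation}
for some $\ep,\tau>0$. Here $T$ is some number greater than $\tau$.
\end{enumerate}
\end{thm}

When $M$ is itself a bounded pseudoconvex domain and $\Theta$ has a global potential, part (A) is due to Ganguly \cite{G1}. Our proof needs no global potential, and it yields (B) at the same time. By Theorem \ref{main}, in case (A) the maximal complete flows on $M$ are in bijection with all admissible currents.

Part (B) also produces nongradient solitons. Any norm $u$ on $\R^{2n}$ is plurisubharmonic, satisfies \eqref{integ}, and defines a current expander with $a=(1,\dots,1)$. The resulting soliton can be gradient only if each difference $u(e^{i\theta}z)-u(z)$ is pluriharmonic. Being even and homogeneous of degree one, the difference must then vanish, so $u$ must be a complex norm.

One would most like to have a test for smoothability on every complex manifold. We do not obtain one. Even on $\C^n$, outside the setting of Theorem \ref{class}(B), we have only the sufficient condition \eqref{integ}.

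\section{Time zero limits of complete flows}\label{limit_sect}

This section contains the proof of Theorem \ref{main}(i).

We begin with notation. In holomorphic coordinates we identify a real $(1,1)$-form $ig_{j\bar k}\,dz^j\wedge d\bar z^k$ with the matrix $(g_{j\bar k})$. We write $\omega_E=dd^c|z|^2$ and $\Delta_E=\tr_{\omega_E}dd^c$. Along a flow we set
$$\Delta=\tr_\omega dd^c,\qquad \Box=\partial_t-\Delta,\qquad |\nabla f|^2=g^{j\bar k}f_jf_{\bar k},\qquad \ell=\log\det\omega .$$
The flow equation reads $\partial_t\omega=dd^c\ell$. B.-L.~Chen's lower bound for the scalar curvature of a complete Ricci flow \cite[Corollary 2.3]{Chen} becomes
\begin{equation}\label{chen}
\partial_t\ell=\Delta\ell\leq\frac nt ,
\end{equation}
and consequently
\begin{equation}\label{mono}
\ell(\sigma)\geq\ell(t)+n\log\frac\sigma t\qquad\text{for }0<\sigma\leq t.
\end{equation}

A \emph{potential} for the flow on a coordinate ball $U$ is a smooth function $\vph$ on $U\times(0,T)$ with
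$$dd^c\vph=\omega,\qquad \partial_t\vph=\ell .$$
One is obtained by solving the first equation at a single time and integrating the second. Any two differ by a time-independent pluriharmonic function.

\begin{lem}\label{trace}
A potential $\vph$ of a complete flow converges as $t\downto0$, pointwise and in $L^1_{loc}(U)$, to a plurisubharmonic function $u\not\equiv-\infty$. Moreover,
\begin{equation}\label{usc}
\limsup_{(y,t)\to(x,0)}\vph(y,t)\leq u(x)\qquad\text{for all }x\in U,
\end{equation}
and
\begin{equation}\label{tangent}
t\,\ell(t)\leq\vph(t)-u+nt .
\end{equation}
\end{lem}

\begin{proof}
Fix a ball $V\Subset U$ and $t_0\in(0,T)$. By \eqref{mono}, $\ell\geq n\log t-C$ on $V\times(0,t_0]$. Hence the smooth plurisubharmonic functions
$$\vph(t)-\int_0^t(n\log\sigma-C)\,d\sigma$$
decrease as $t\downto0$. Their limit $u$ is plurisubharmonic or identically $-\infty$, and it satisfies \eqref{usc}. Integrating \eqref{mono} over $\sigma\in(0,t)$ gives \eqref{tangent}.

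To exclude $u\equiv-\infty$ we use a local mass estimate of the kind familiar for fast diffusion equations \cite{HePi}. Take a nonzero $\chi\in C_c^\infty(V)$ with $0\leq\chi\leq1$, and set
$$S=\tr_{\omega_E}\omega,\qquad m(t)=\int\chi^4S\,dV .$$
Since $\ell\leq n\log S\leq2n\sqrt S$, we have
\begin{equation}\label{ellbound}
|\ell|\leq2n\sqrt S+C(1+|\log t|)\qquad\text{on }V\times(0,t_0].
\end{equation}
Using $\partial_tS=\Delta_E\ell$ and $|\Delta_E\chi^4|\leq C\chi^2$, we obtain
$$|m'(t)|=\Big|\int\ell\,\Delta_E\chi^4\,dV\Big|\leq C(1+|\log t|)(1+m(t)).$$
Thus $m$ is bounded on $(0,t_0]$, and \eqref{ellbound} gives $\int_0^{t_0}\!\int\chi^4|\ell|\,dV dt<\infty$. So $u\not\equiv-\infty$, and convergence in $L^1_{loc}$ follows by monotone convergence.
\end{proof}

By Lemma \ref{trace}, $\omega(t)$ converges weakly to a closed positive current $\Theta$, given locally by $dd^cu$. For the Lelong numbers we use a barrier of the type found in \cite{DL}.

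\begin{claim}
The current $\Theta$ is admissible.
\end{claim}

\begin{proof}
Suppose not. Then, in suitable coordinates, $u\leq\gamma\log|z|^2+C$ on a closed ball $\overline B\subset U$ centred at the origin, for some $\gamma>0$. Fix $0<t_0<\min\{T,\gamma/n\}$, and for $\ep\in(0,1)$ define
$$\Phi=(\gamma-nt)\log(|z|^2+\ep)+A(1+t).$$
We have $0<dd^c\log(|z|^2+\ep)\leq\omega_E/(|z|^2+\ep)$. So if $A>n\log\gamma$, then
$$\log\det dd^c\Phi<\partial_t\Phi\qquad\text{for }0\leq t\leq t_0.$$
The function $\vph$ is bounded above on $\overline B\times(0,t_0]$. We can therefore choose $A$, independently of $\ep$, so that $\vph<\Phi$ on $\partial B\times(0,t_0]$ and $u\leq\Phi(\cdot,0)-1$ on $\overline B$. By \eqref{usc}, $\vph<\Phi$ on $\overline B$ for small $t$.

At a first point where $\vph=\Phi$ we would have
$$\partial_t\Phi\leq\partial_t\vph=\log\det dd^c\vph\leq\log\det dd^c\Phi,$$
which is impossible. Hence $\vph(0,t_0)\leq(\gamma-nt_0)\log\ep+A(1+t_0)$. Letting $\ep\downto0$ contradicts the finiteness of $\vph(0,t_0)$.
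\end{proof}

\emph{Theorem \ref{main}(i) is now proved.}

\section{Uniqueness of complete flows}

We turn to Theorem \ref{main}(ii) and Corollary \ref{cone}. Besides \eqref{chen}, the only geometric input is Perelman's estimate for the distance function \cite[Lemma 8.3]{Pe}, which we recall in barrier form.

\begin{lem}\label{dist}
Let $\omega(t)$, $t\in[t_0,t_1]$, be a complete flow, and let $d(x,t)$ be the distance at time $t$ from a fixed point $p$ to $x$. Then $d$ is continuous and proper on $M\times[t_0,t_1]$. There is a constant $C$ with the following property. Near each $(x,t)$ with $d(x,t)\geq1$ there is a smooth function $\ti d\geq d$ such that, at $(x,t)$,
$$\ti d=d,\qquad|\nabla\ti d|\leq1,\qquad\Box\ti d\geq-C .$$
\end{lem}

\begin{proof}
A closed ball at a given time is compact, and the metrics at nearby times are uniformly close on it. This gives continuity and properness. In particular, the Ricci curvature is bounded on $\{d\leq1\}$.

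Working with the metric at time $t$, take a unit speed minimising geodesic $\gamma$ from $p$ to $x$. Extend each small $V\in T_xM$ along $\gamma$ by parallel transport, and put $h(r)=\min\{r,1\}$. Let $\ti d(\exp_xV,t')$ be the length, at time $t'$, of the curve $r\mapsto\exp_{\gamma(r)}(h(r)V(r))$. The first and second variation formulae give, at $(x,t)$, that $|\nabla\ti d|^2=\frac12$ and
$$\partial_t\ti d=-\frac12\int\Ric(\dot\gamma,\dot\gamma)\,dr,\qquad
\Delta\ti d=\frac12\int\big((2n-1)h'^2-h^2\Ric(\dot\gamma,\dot\gamma)\big)dr .$$
Therefore $\Box\ti d=-\frac12\int_0^1\big(2n-1+(1-r^2)\Ric(\dot\gamma,\dot\gamma)\big)dr\geq-C$.
\end{proof}

Fix, for the rest of the paper, a smooth nonincreasing function $\eta:\R\to[0,1]$ that equals $1$ on $(-\infty,1]$ and is positive exactly on $(-\infty,2)$.

Let $\omega$ and $\ti\omega$ be complete flows on $M\times(0,T)$ with the same limit. On each coordinate ball choose potentials $\vph$ and $\ti\vph$. After adding a pluriharmonic function to one of them, we may assume that they have the same limit $u$.

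We have no control on the growth of $\ti\vph-\vph$ at spatial infinity. To get around this we double the time variable, as one does in the theory of viscosity solutions. We then compare $\ti\vph$ at time $t$ with the tangent line to $\vph$ at a later time $s$. Define
$$W(x,t,s)=\ti\vph(x,t)-\vph(x,s)+(s-t)\,\ell(x,s).$$
On the dense set where $u>-\infty$,
$$W=\int_0^t\log\frac{\ti\omega(\sigma)^n}{\omega(s)^n}\,d\sigma+\int_0^s\log\frac{\omega(s)^n}{\omega(\sigma)^n}\,d\sigma .$$
Hence $W$ is a well-defined smooth function on $M\times(0,T)^2$.

Let $\Delta$ be the Laplacian of $\omega(s)$, and put $A=\tr_{\omega(s)}\ti\omega(t)$. Then
$$\partial_sW=(s-t)\Delta\ell,\qquad\Delta W=A-n+(s-t)\Delta\ell,$$
so $(\partial_s-\Delta)W=n-A$. For every $\alpha>0$, the arithmetic-geometric mean inequality gives
$$\partial_tW=\log\frac{\ti\omega(t)^n}{\omega(s)^n}\leq n\log\frac An\leq\alpha A-n-n\log\alpha .$$
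Writing $\mathcal L_\alpha=\partial_t+\alpha(\partial_s-\Delta)$, we deduce that
\begin{equation}\label{key}
\mathcal L_\alpha W\leq n(\alpha-1)-n\log\alpha\qquad\text{for all }\alpha>0.
\end{equation}
We can thus weaken the diffusion by a factor $\alpha$ at a cost that is only logarithmic. This is what allows us to use a barrier that blows up on the boundary of a large ball.

\begin{claim}\label{Wclaim}
For $0<t<s<T$ we have $W\leq n(s-t)$.
\end{claim}

\begin{proof}
Fix $0<\delta<S<T$ and $\ep>0$, and let
$$D=\{(t,s): t>0,\ t+\delta\leq s\leq S\}.$$
Let $d(x,s)$ be the function from Lemma \ref{dist} for the flow $\omega(s)$, $s\in[\delta,S]$. Put $F=-2n\log\eta$ on $(-\infty,2)$. Then $F\geq0$, $F'\geq0$, and
\begin{equation}\label{F}
e^{-F/n}(F'+|F''|)\leq C.
\end{equation}
For $L\geq1$ set $b=F(d/L)$, and consider
$$Z=W-n(s-t)-t(\ep+b)\qquad\text{for }(t,s)\in D,\ d(x,s)<2L .$$
We show that $Z\leq0$ when $L$ is large. Suppose that $Z$ is positive somewhere.

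By \eqref{usc} for $\ti\vph$ and \eqref{tangent} for $\vph$,
$$\limsup_{(y,t,s')\to(x,0,s)}W(y,t,s')\leq u(x)-\vph(x,s)+s\,\ell(x,s)\leq ns .$$
The set $\{d\leq2L\}\subset M\times[\delta,S]$ is compact, so $\limsup_{t\downto0}Z\leq0$ uniformly. When $t$ is bounded away from zero, $Z\to-\infty$ uniformly as $d\to2L$. Therefore $Z$ attains a positive maximum at some $(x,t,s)$.

If $d(x,s)<1$, then $b$ vanishes nearby. Otherwise we replace $d$ by $\ti d$ in the definition of $b$, and $Z$ retains a local maximum. Now take $\alpha$ to be the number
$$\alpha=e^{-b(x,s)/n}\in(0,1].$$
Because $\alpha\leq1$, the pair $(t-r,s-\alpha r)$ lies in $D$ for small $r\geq0$. So $(\partial_t+\alpha\partial_s)Z\geq0$ at our point. Since also $\Delta Z\leq0$ there, we have $\mathcal L_\alpha Z\geq0$.

On the other hand, Lemma \ref{dist} and \eqref{F} give $\alpha(\partial_s-\Delta)b\geq-C/L$, with $C$ independent of $L$. Together with \eqref{key}, this shows that at our point
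\begin{align*}
\mathcal L_\alpha W&\leq n(\alpha-1)+b,\\
\mathcal L_\alpha\big(n(s-t)\big)&=n(\alpha-1),\\
\mathcal L_\alpha\big(t(\ep+b)\big)&\geq\ep+b-CS/L .
\end{align*}
Hence $0\leq\mathcal L_\alpha Z\leq-\ep+CS/L$, which is false for large $L$.

At any fixed point, $b$ vanishes once $L$ is large. So $W\leq n(s-t)+\ep t$ on $M\times D$, and the claim follows since $\ep$, $\delta$ and $S$ were arbitrary.
\end{proof}

Letting $s\downto t$ in Claim \ref{Wclaim} gives $\ti\vph\leq\vph$. Exchanging the two flows gives $\ti\vph=\vph$, so $\ti\omega=\omega$. \emph{Theorem \ref{main}(ii) is now proved.}

\begin{proof}[Proof of Corollary \ref{cone}]
Let $\Theta$ be admissible and let $E$ be a proper analytic subset. By the Skoda-El Mir theorem and the support theorem \cite[Chapter III, \S2]{De}, the part of $\Theta$ carried by $E$ is a nonnegative combination of the currents of integration over the hypersurface components of $E$. The coefficients vanish because the Lelong numbers do. So the two limits agree on all of $M$, and Theorem \ref{main}(ii) applies.
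\end{proof}

\section{Expanders versus currents}

With Theorem \ref{main} available, we can deduce Theorem \ref{corresp} by the scaling argument used in \cite{PT}.

Let $(M,\omega,X)$ be an expanding soliton. By Theorem \ref{main}(i), the flow \eqref{solflow} has an admissible limit $\Theta$. This flow satisfies
\begin{equation}\label{selfsim}
e^{-s}\psi_s^*\omega(e^st)=\omega(t),
\end{equation}
and letting $t\downto0$ shows that $(M,\Theta,X)$ is a current expander. It is smoothable by definition. By Theorem \ref{main}(ii), $\Theta$ determines $\omega$.

Conversely, let $(M,\Theta,X)$ be a current expander, and let $\omega(t)$, $t\in(0,T)$, be a complete flow with limit $\Theta$. For each $s\in\R$, the left-hand side of \eqref{selfsim} is a complete flow on $(0,e^{-s}T)$ with limit $e^{-s}\psi_s^*\Theta=\Theta$. By Theorem \ref{main}(ii), these flows agree on their common intervals. They therefore define a complete flow on $(0,\infty)$ that satisfies \eqref{selfsim}. Taking $s=-\log t$ gives \eqref{solflow} with $\omega=\omega(1)$. So $(M,\omega(1),X)$ is an expanding soliton with current $\Theta$.

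If the soliton is trivial, then $\omega(t)=t\omega$ and $\Theta=0$. If $\Theta=0$, then $\psi_s^*\omega(t)$ and $\omega(t)$ have the same limit, so they are equal and $X$ is Killing.

Finally, let $f:M_1\to M_2$ be a biholomorphism with $f_*X_1=X_2$. If $f^*\omega_2=\omega_1$, then $f$ matches the flows and hence their limits. If $f^*\Theta_2=\Theta_1$, then $f^*\omega_2(t)$ and $\omega_1(t)$ have the same limit, so $f^*\omega_2=\omega_1$. \emph{Theorem \ref{corresp} is now proved.}

\section{Existence of complete flows}

Our aim here is Theorem \ref{exist}, part (A) of which implies Theorem \ref{class}(A).

In case (A) we may assume that $M$ is itself a bounded pseudoconvex domain. Indeed, a complete flow on the universal cover that starts from the lift of $\Theta$ is invariant under deck transformations by Theorem \ref{main}(ii), and so descends. After a dilation we may also assume that $M\subset\{|z|<\frac1{10}\}$.

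\subsection{Two estimates for complete flows}

The first estimate below is a version of the parabolic Schwarz lemma \cite{ST}. The second is a parabolic form of the gradient estimate that Mok and Yau \cite{MY} used to prove completeness of K\"ahler-Einstein metrics. Both are localised as in \cite{Chen}.

\begin{lem}\label{estimates}
Let $\omega(t)$, $t\in[t_0,t_1]$, be a complete flow.
\begin{enumerate}
\item[(i)] Let $\theta$ be a K\"ahler form with bisectional curvature at most $K$, where $K\geq0$. If a smooth function $q\geq0$ satisfies $\Box q\geq(K+1)\tr_\omega\theta$, then
$$\tr_\omega\theta\leq\frac{e^q}{t-t_0}.$$
\item[(ii)] If a smooth function $w\geq1$ satisfies $\Box w=0$ and $\partial_tw\leq\Lambda$, where $\Lambda\geq0$, then
$$|\nabla\log w|^2\leq\max\Big\{2\Lambda,\frac{4n}{t-t_0}\Big\}.$$
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to treat $t=t_1$. Suppose that $c>0$, and that a smooth function $Q\geq0$ satisfies
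\begin{equation}\label{Q}
\Box Q\leq-cQ^2+2\sqrt Q\,|\nabla Q|\qquad\text{wherever }Q>Q_0 .
\end{equation}
We first show that $Q(t_1)\leq\max\{Q_0,\,1/(c(t_1-t_0))\}$.

Let $\xi=\eta(d/L)^2$ for $L\geq1$, and let $y$ be the maximum of $(t-t_0)\xi Q$, which we may assume is positive. If $Q\leq Q_0$ at the maximum point, then $y\leq(t_1-t_0)Q_0$. Otherwise, after replacing $d$ by $\ti d$ if $d\geq1$, at this point we have
$$\Box\xi\leq C/L,\qquad|\nabla\xi|^2\leq C\xi/L^2,\qquad\xi\nabla Q=-Q\nabla\xi,\qquad\Box\big((t-t_0)\xi Q\big)\geq0.$$
Expanding the last inequality, inserting \eqref{Q} and dividing by $Q$ gives
$$cy\leq1+C(1+\sqrt y)/L.$$
Letting $L\to\infty$ proves the bound on $Q(t_1)$.

For (i), put $S=\tr_\omega\theta$ and $Q=Se^{-q}$. The Schwarz lemma computation gives $\Box\log S\leq KS$. Hence $\Box\log Q\leq-S\leq-Q$, and so $\Box Q\leq-Q^2$. This is \eqref{Q} with $c=1$ and $Q_0=0$.

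For (ii), put $f=\log w$ and $Q=|\nabla f|^2$, so that $\Box f=Q$. The Ricci term in Bochner's formula cancels against the evolution of the metric, leaving
$$\Box Q\leq-\tfrac1n(\Delta f)^2+2\sqrt Q\,|\nabla Q| .$$
Since $\Delta f=\partial_tf-Q\leq\Lambda-Q$, we obtain \eqref{Q} with $c=\frac1{4n}$ and $Q_0=2\Lambda$.
\end{proof}

\subsection{Approximating flows}

Exhaust $M$ by smoothly bounded strictly pseudoconvex domains $\Omega_j\Subset\Omega_{j+1}$. Choose defining functions $r_j$ that are strictly plurisubharmonic near $\overline\Omega_j$, with $-1\leq r_j<0$ on $\Omega_j$. We need the following facts from Cheng and Yau \cite{CY}. The metric $\hat\omega_j=-dd^c\log(-r_j)$ is complete, with bounded geometry of all orders. Smooth functions and forms on $\overline\Omega_j$ have bounded covariant derivatives of all orders with respect to it. Finally, $\log\det\hat\omega_j+(n+1)\log(-r_j)$ is smooth on $\overline\Omega_j$.

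Let $\kappa_j$ be a standard radial mollifier at scale $\ep_j\downto0$. We take $\ep_j$ so small that $\Theta*\kappa_j$ is defined near $\overline\Omega_j$ and $\ep_j\log(-r_j)\to0$ locally uniformly. Set
$$\omega_j(0)=\Theta*\kappa_j+\ep_j\hat\omega_j .$$
This metric is uniformly equivalent to $\hat\omega_j$ and has bounded geometry of all orders. For every $\tau'>0$ there is a function $F$, bounded together with all its covariant derivatives, such that
$$\omega_j(0)-\tau'\Ric(\omega_j(0))+dd^cF=\omega_j(0)+(n+1)\tau'\hat\omega_j .$$
Lott and Zhang \cite[Theorem 4.1]{LZ} show that if the left-hand side is uniformly equivalent to the initial metric for such an $F$, then the flow exists on $[0,\tau')$ and each time slice is uniformly equivalent to the initial metric. (They state this for the normalised flow.) We thus obtain complete flows $\omega_j(t)$ on $\Omega_j\times[0,\infty)$. For each $t$, the function $\ell_j=\log\det\omega_j$ tends to $\infty$ at $\partial\Omega_j$.

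Let $u$ be a local potential for $\Theta$. In case (B) we use the given global one. Define
$$u_j=u*\kappa_j-\ep_j\log(-r_j)\geq u,\qquad\vph_j(t)=u_j+\int_0^t\ell_j\,d\sigma .$$
Then $\vph_j$ is a potential for $\omega_j$, with limit $u_j$.

To bound $\vph_j$ from above, take a ball $B=B_r(x)$, $r\leq1$, compactly contained in its domain. Put $b=-\log(r^2-|z-x|^2)\geq0$, so that $\det dd^cb=r^2e^{(n+1)b}$. The function
$$\Phi=\sup_Bu_j+(n+1)tb+n\int_0^t\log((n+1)\sigma)\,d\sigma$$
satisfies $\partial_t\Phi\geq\log\det dd^c\Phi$, and tends to $\infty$ at $\partial B$ for $t>0$. By the maximum principle, $\vph_j\leq\Phi$. In particular,
\begin{equation}\label{upper}
\vph_j(x,t)\leq\sup_{B_r(x)}u_j+k_r(t),
\end{equation}
where $k_r$ is a continuous function, independent of $j$, with $k_r(0)=0$.

\subsection{Lower bounds}

\begin{claim}\label{lower}
With $T=\infty$ in case (A), and for some $T>\tau$ in case (B), the following hold with constants independent of $j$.
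\begin{enumerate}
\item[(i)] $\vph_j(t)\geq(1-t/T)\,u+nt\log t-Ct$ for $0<t<T$.
\item[(ii)] There is an exhaustion function $E\geq1$ on $M$ with the following property. Given $0<t_0<t_1<T$, there are constants $C_0$ and $\Lambda$ such that the function
$$w_j=\begin{cases}\ell_j+C_0&\text{in case (A),}\\(T-t)\ell_j+\vph_j+nt+C_0&\text{in case (B),}\end{cases}$$
satisfies $\Box w_j=0$, $\partial_tw_j\leq\Lambda$ and $w_j\geq E$ on $\Omega_j\times[t_0,t_1]$.
\item[(iii)] On each compact subset of $M\times(0,T)$ we have $\tr_{\omega_j}\omega_E\leq C(1+e^{C\ell_j})$ for large $j$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof in case (A)]
We use the barrier of Mok and Yau \cite{MY}. By Oka's lemma, $D=-\log\operatorname{dist}(\cdot,\partial M)$ is plurisubharmonic, and by our normalisation $D>2$. Let $\chi(y)=y-\log y$, which is increasing for $y>1$ and has $\chi''=y^{-2}$. Set $E=\chi(D)$.

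Fix $t>0$. The function $\ell_j-E-|z|^2$ attains its minimum $m$ at some $x\in\Omega_j$. Near $x$, define a smooth function $\phi$ by
$$\ell_j=\chi(\phi)+|z|^2+m.$$
Then $\phi$ touches $D$ from above at $x$, so $dd^c\phi\geq0$ at $x$. It also touches $-\log|z-x'|$ from above, where $x'$ is a point of $\partial M$ nearest to $x$. Hence $\sum_k|\partial_k\phi|^2=e^{2D}/4$ at $x$. It follows that, at $x$,
$$dd^c\ell_j\geq\omega_E+D^{-2}\,i\partial\phi\wedge\bar\partial\phi,\qquad\det dd^c\ell_j\geq\frac{e^{2D}}{4D^2}\geq\frac{e^E}4 .$$
By \eqref{chen} and the arithmetic-geometric mean inequality,
$$\frac nt\geq\Delta\ell_j\geq n\Big(\frac{e^{E-\ell_j}}4\Big)^{1/n}\qquad\text{at }x.$$
Thus $m\geq n\log t-2$, and so $\ell_j\geq E+n\log t-2$ throughout $\Omega_j$. Integrating in time gives (i), and combining with \eqref{chen} gives (ii).

For (iii), apply Lemma \ref{estimates}(i) with $\theta=\omega_E$, $K=0$ and $q=1-|z|^2$. This gives $\tr_{\omega_j}\omega_E\leq e/t$.
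\end{proof}

\begin{proof}[Proof in case (B)]
Write $\rho=\log(1+|z|^2)$ and $\omega_{FS}=dd^c\rho$, so that $\det\omega_{FS}=e^{-(n+1)\rho}$. Choose $p>1$ and $\lambda>0$ with
$$(p-1)(n+1)+\lambda/\tau\leq\ep,$$
and let $T=p\tau$. By \eqref{integ}, the function $\exp\big((n+1)\rho+(\lambda\rho-u)/T\big)$ lies in $L^p(\mathbb{CP}^n,\omega_{FS}^n)$.

Take $\chi_j\in C_c^\infty(\C^n)$ with $0\leq\chi_j\leq1$ and $\chi_j=1$ on $\Omega_j$, and set
$$F_j=1+\chi_j\exp\big((n+1)\rho+(\lambda\rho-u*\kappa_j)/T\big).$$
These are smooth positive functions on $\mathbb{CP}^n$, and they are bounded in $L^p$ because $u*\kappa_j\geq u$. Yau's theorem \cite{Yau} provides smooth $v_j$ with
$$\omega_{FS}+dd^cv_j>0,\qquad(\omega_{FS}+dd^cv_j)^n=c_jF_j\,\omega_{FS}^n,\qquad\sup v_j=0,$$
where the normalising constants satisfy $C^{-1}\leq c_j\leq1$. By Ko{\l}odziej's estimate for densities bounded in $L^p$ \cite{Ko}, $|v_j|\leq C$.

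Put $\Psi_j=\lambda(\rho+v_j)-C_1$. For large $C_1$, independent of $j$,
$$\log\det dd^c\Psi_j\geq\frac{\Psi_j-u_j}T+n\qquad\text{on }\Omega_j .$$
By \eqref{tangent}, $\vph_j(T)$ satisfies the opposite inequality. That inequality also shows that $\vph_j(T)\to\infty$ at $\partial\Omega_j$. Comparing the two at a minimum of $\vph_j(T)-\Psi_j$ gives
\begin{equation}\label{proper}
\vph_j(T)\geq\Psi_j\geq\lambda\rho-C .
\end{equation}

By \eqref{chen}, $\vph_j(t)-nt\log t$ is concave in $t$, so \eqref{proper} implies (i).

Next, $\Box\ell_j=0$ and $\Box\vph_j=\ell_j-n$. Hence $\Box w_j=0$ and
$$\partial_tw_j=(T-t)\partial_t\ell_j+n\leq nT/t.$$
By \eqref{mono},
$$\vph_j(T)\leq\vph_j(t)+(T-t)\ell_j(t)+nT\log(T/t).$$
So \eqref{proper} gives (ii) with $E=1+\lambda\rho$.

Finally, $\Box(w_j-\lambda\rho)=\lambda\tr_{\omega_j}\omega_{FS}$, and $\omega_{FS}$ has bisectional curvature at most $2$. Lemma \ref{estimates}(i), with $q=3(w_j-\lambda\rho)/\lambda$, gives
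$$\tr_{\omega_j}\omega_{FS}\leq\frac{e^{3w_j/\lambda}}{t-t_0}.$$
Since $\vph_j$ is locally bounded above by \eqref{upper}, this implies (iii).
\end{proof}

\subsection{Passing to the limit}

The estimates that follow hold locally uniformly on $M\times(0,T)$, for large $j$. By Claim \ref{lower}(iii),
\begin{equation}\label{laplace}
0<\Delta_E\vph_j=\tr_{\omega_E}\omega_j\leq e^{\ell_j}(\tr_{\omega_j}\omega_E)^{n-1}\leq C(1+e^{C\ell_j}).
\end{equation}
By \eqref{tangent} and \eqref{upper} we have $t\ell_j\leq C-u$, so the right-hand side is at most $C(1+e^{-Cu})$. Because $u$ has zero Lelong numbers, Skoda's theorem \cite{Sk} says that $e^{-cu}$ is locally integrable for every $c>0$. Thus $\Delta_E\vph_j(t)$ is bounded in $L^{2n}_{loc}$.

By \eqref{upper} and Claim \ref{lower}(i), $|\vph_j|\leq C+|u|$. The interior $W^{2,2n}$ estimate and Sobolev embedding now show that $\vph_j$ is locally uniformly bounded. Then \eqref{mono} gives
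$$\ell_j(t)\leq\frac2t\big(\vph_j(t)-\vph_j(t/2)\big)+n\leq C .$$
Returning to Claim \ref{lower}(iii) and \eqref{laplace}, we obtain $C^{-1}\omega_E\leq\omega_j\leq C\omega_E$.

For a K\"ahler-Ricci flow, such a local two-sided bound implies interior bounds on all derivatives \cite{SW}. So a subsequence of $\omega_j$ converges smoothly locally to a K\"ahler-Ricci flow $\omega(t)$ on $M\times(0,T)$. We may assume that on each of countably many balls covering $M$, the functions $\vph_j$ converge smoothly to a potential $\vph$.

To see that $\omega(t_1)$ is complete for $t_1\in(0,T)$, apply Lemma \ref{estimates}(ii) to $w_j$ on $\Omega_j\times[t_1/2,t_1]$. In the limit we obtain a smooth function $w\geq E$ on $M$ with $|\nabla\log w|\leq C$ with respect to $\omega(t_1)$. Since $w$ is proper, $\omega(t_1)$ is complete.

Finally, \eqref{upper} and Claim \ref{lower}(i) give, for small $r$,
$$(1-t/T)\,u(x)+nt\log t-Ct\leq\vph(x,t)\leq\sup_{B_{2r}(x)}u+k_r(t).$$
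Let $t\downto0$ and then $r\downto0$. As $u$ is upper semicontinuous, $\vph(t)\to u$ pointwise. By Lemma \ref{trace}, the flow has limit $\Theta$. \emph{Theorem \ref{exist} is now proved.}

\section{Gradient expanding solitons on $\C^n$}

It remains to establish Theorem \ref{class}(B). Write $X=X_a$ and $\beta=2\sum_ka_k$, so that $\psi_s$ multiplies Lebesgue measure by $e^{\beta s}$. Let $\mathbb T$ be the closure of the group of unitary maps $z\mapsto(i\theta)\cdot z$, $\theta\in\R$, which is generated by $JX$.

The form $\mathcal L_{JX}\omega$ is, up to sign, the exterior derivative of the one-form dual to $X$. So a soliton $(\C^n,\omega,X)$ is gradient exactly when $\omega$ is $\mathbb T$-invariant. Note also that a $\mathbb T$-invariant pluriharmonic function on $\C^n$ is constant, because every nonconstant holomorphic monomial averages to zero over $\mathbb T$.

We will use Kiselman's minimum principle \cite{Ki}. Suppose $\Omega\subset\C^n\times\C$ is a pseudoconvex domain that is invariant under imaginary translations of the last variable $\zeta$, has connected fibres, and projects onto $\C^n$. If $v$ is plurisubharmonic on $\Omega$ and independent of $\operatorname{Im}\zeta$, then $\inf_\zeta v$ is plurisubharmonic or identically $-\infty$.

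Let $G$ be $a$-balanced and pseudoconvex, and write $u=u_G$. Then $G=\{u<1\}$, and
\begin{equation}\label{hom}
u\geq0,\qquad u(\zeta\cdot z)=e^{\re\zeta}u(z).
\end{equation}
Apply the minimum principle to $\re\zeta$ on $\{(z,\zeta):(-\zeta)\cdot z\in G\}$. It shows that $\log u$ is plurisubharmonic or identically $-\infty$. Hence $u$ is plurisubharmonic and locally bounded, and $(\C^n,dd^cu,X)$ is a current expander.

Conversely, a plurisubharmonic function $u$ satisfying \eqref{hom} is the Minkowski function of the $a$-balanced pseudoconvex domain $\{u<1\}$. Such a $u$ is determined by $dd^cu$, since it is $\mathbb T$-invariant and vanishes at the origin.

\begin{lem}\label{suff}
If $G$ has finite measure, then $dd^cu_G$ is the current of a gradient soliton.
\end{lem}

\begin{proof}
Let $u=u_G$ and $N(z)=\sum_k|z_k|^{1/a_k}$, so that $N\circ\psi_s=e^sN$. The sets $\psi_k(A)$, $k\in\mathbb Z$, with $A=\{1\leq N<e\}$, partition $\C^n\setminus\{0\}$. Therefore
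$$|G|=\int_A\ \sum_{k:\,e^ku<1}e^{\beta k}\,dV\geq e^{-\beta}\int_Au^{-\beta}\,dV .$$
By scaling, $e^{-\beta\log u}$ is locally integrable away from the origin. Berndtsson's openness theorem \cite{Be} states that if $v$ is plurisubharmonic and $e^{-v}$ is integrable near a point, then so is $e^{-pv}$ for some $p>1$. Since $\overline A$ is compact, $\int_Au^{-\beta-\delta}\,dV<\infty$ for some $\delta>0$.

For $\gamma\in\{0,\delta\}$ it follows that
$$\int_{\C^n}N^\gamma e^{-u}\,dV=\int_AN^\gamma\sum_{k\in\mathbb Z}e^{(\beta+\gamma)k}e^{-e^ku}\,dV\leq C\int_Au^{-\beta-\gamma}\,dV<\infty .$$
As $1+|z|^2\leq C(1+N)^{2\max a_k}$, condition \eqref{integ} holds with $\tau=1$. Theorems \ref{exist} and \ref{corresp} now provide a soliton. It is $\mathbb T$-invariant by Theorem \ref{main}(ii), hence gradient.
\end{proof}

\begin{lem}\label{nec}
The current of every gradient soliton $(\C^n,\omega,X)$ equals $dd^cu_G$ for an $a$-balanced pseudoconvex domain $G$ of finite measure.
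\end{lem}

\begin{proof}
By averaging, choose a $\mathbb T$-invariant potential $\vph$ on $\C^n$ for the flow \eqref{solflow}, and let $u$ be its limit. Taking determinants in \eqref{selfsim} gives
$$\ell(\psi_sz,e^st)=\ell(z,t)+(n-\beta)s .$$
In particular $\ell(0,t)$ is integrable near $t=0$, so we may normalise $u(0)=0$. The function
$$e^{-s}\vph(\psi_sz,e^st)-(n-\beta)st$$
is another invariant potential with the same normalisation, so it equals $\vph$. Letting $t\downto0$ gives $u\circ\psi_s=e^su$. Differentiating at $s=0$ instead gives
\begin{equation}\label{f}
f:=X\vph=\vph-t\ell+(n-\beta)t .
\end{equation}

The function $\zeta\mapsto\vph(\zeta\cdot z,t)$ is subharmonic and independent of $\operatorname{Im}\zeta$. So $s\mapsto\vph(\psi_sz,t)$ is convex, and it tends to $\vph(0,t)$ as $s\to-\infty$. Consequently $f\geq0$, $f$ is nondecreasing along the flow of $X$, and $\vph(z,t)\geq\vph(0,t)$. Thus $u$ satisfies \eqref{hom}, and $u=u_G$ for $G=\{u<1\}$.

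We next show that, for all $t,\lambda>0$,
\begin{equation}\label{mass}
\int_{\{f(t)<\lambda\}}\omega(t)^n\leq C\lambda^n,
\end{equation}
where $C$ depends only on $a$. By the minimum principle,
$$v(z)=\inf_{s>0}\big(\vph(\psi_{-s}z,t)+\lambda s\big)$$
is plurisubharmonic. It is bounded below by $\vph(0,t)$. On the open set $\{f(t)<\lambda\}$ the expression in brackets increases with $s$, so $v=\vph(t)$ there.

Put $\gamma=\lambda/(2\min a_k)$. The choice $\lambda s=\gamma\log(1+|z|^2)$ makes $|\psi_{-s}z|\leq1$, so
$$v\leq\gamma\log(1+|z|^2)+C_t.$$
A locally bounded plurisubharmonic function with this growth has total Monge-Amp\`ere mass at most $\gamma^n\int\omega_{FS}^n$; see \cite[Theorem 5.6.1]{Kl}. This proves \eqref{mass}. Integrating \eqref{mass} against $\frac12e^{-\lambda/2}d\lambda$ gives
\begin{equation}\label{expmass}
\int_{\C^n}e^{\ell(t)-f(t)/2}\,dV\leq C\qquad\text{for all }t>0.
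\end{equation}

By \eqref{f} and \eqref{chen}, $\partial_tf\geq-\beta$. By \eqref{mono},
$$\ell(z,1)\geq\vph(z,2)-\vph(z,1)-n\geq\vph(0,2)-\vph(z,1)-n.$$
Combining these with \eqref{f}, we find for $0<t\leq1$ that
$$f(t)\leq f(1)+\beta\leq2\vph(1)+C .$$
Therefore
$$-u=\int_0^1\ell\,dt-\vph(1)\leq C+\int_0^1\Big(\ell-\frac f2\Big)dt .$$
Jensen's inequality and \eqref{expmass} now yield
$$e^{-1}|G|\leq\int_{\C^n}e^{-u}\,dV\leq C\int_0^1\!\!\int_{\C^n}e^{\ell-f/2}\,dV\,dt<\infty. \qedhere$$
\end{proof}

Lemmas \ref{suff} and \ref{nec}, together with Theorem \ref{corresp}, give the bijection in Theorem \ref{class}(B). If $(\C^n,dd^cu_G,X)$ is smoothable, then its soliton is $\mathbb T$-invariant by Theorem \ref{main}(ii), so $G$ has finite measure by Lemma \ref{nec}. \emph{Theorem \ref{class} is now proved.}

\end{document}
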